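# Berry–Robnik factorization of level statistics in generic smooth billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the independence assumption of the Berry–Robnik theory for the levels in the core of a stable island of a generic smooth convex plane billiard. At high energy these levels form a Poisson process which is independent of all other Dirichlet eigenvalues, so the gap probability factorizes. Only the shape of the table is random, and nothing is assumed about the dynamics outside the island. The result covers a neighbourhood of the billiard in which Prosen observed Berry–Robnik statistics numerically. The distribution of the remaining levels is not identified.

&nbsp;

Following Percival [1], Berry and Robnik [2] proposed that the spectrum of a system with mixed phase space is a superposition of regular and chaotic levels. The probability that an unfolded interval of length $S$ contains no level should then be
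$$E(S)=e^{-\rho_1S}E_{\rm GOE}(\rho_2S),\tag{1}$$
where $\rho_1$ and $\rho_2=1-\rho_1$ are the regular and chaotic fractions of phase space. The formula rests on three assumptions: (i) the regular levels are Poissonian, (ii) they are independent of the other levels, and (iii) the other levels obey random matrix statistics. Prosen [3] confirmed (1) numerically, near level number $8\cdot10^6$, in the desymmetrized billiard
$$r_{\rm P}(\phi)=1+0.04\cos4\phi .\tag{2}$$
At lower energies he found Brody-like repulsion. Later computations support the same picture [4,5].

Rigorous work on mixed systems has mostly concerned the location of eigenfunctions. It includes Weyl laws for divided phase space [6], Percival's splitting in mushrooms [7], and scarring on KAM tori [8]. Poisson statistics were proved by Sinai and Major for lattice models with rough random action functions [9]. I know of no proof of (ii) for a smooth billiard. The difficulty is that chaotic orbits visit every piece of boundary that regular orbits visit. A change of shape therefore cannot be aimed at the regular levels alone.

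Here we prove (i) and (ii) for a family of tori of positive measure. We show that a narrow bump, placed where a torus folds over the boundary, moves the level of that torus and usually no neighbouring level. This needs a local Weyl law conditioned on the presence of a regular level, which is the main new step. Moving levels by changing the shape is an idea used in [10,7,8]. We also borrow spectral averaging [11] and fractional moments [12] from the theory of random operators, and the last step is in the spirit of Chen's method [13].

We describe a table $\Omega$ by its polar function $r(\phi)$. Let $\mathcal U$ be the open set of smooth tables of positive curvature which have an elliptic two-bounce orbit with non-zero twist and no resonance of order $\le N_0$. Here $N_0$ is a large absolute constant.

The table (2) belongs to $\mathcal U$. Its curvature is positive because $r_{\rm P}-r_{\rm P}''\ge0.32$. The orbit along $\phi=\pi/4$ has chord length $l=48/25$. At its ends the boundary is the graph of $\kappa x^2/2+\kappa_4x^4/24+\dots$, with $\kappa=25/72$ and $\kappa_4=11.84/0.96^4$. The return map has half-trace $2(1-l\kappa)^2-1=-7/9$. Its rotation number is therefore irrational, by Niven's theorem. There are no cubic terms, so the twist is a non-zero multiple of the quartic part of the chord length averaged over the linearized motion. This average is proportional to $-\kappa_4/32+\kappa^3/8-\kappa^2/16l=(\kappa^3-\kappa_4)/32\ne0$.

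To define generic tables we use the random function
$$w(\phi)=\sum_{j\ge0}\sigma_j(\zeta_j\cos j\phi+\zeta_j'\sin j\phi).$$
The $\zeta_j,\zeta_j'$ are independent standard Gaussians, and the $\sigma_j>0$ decay faster than any power. Analytic boundaries are allowed.

Let $\lambda_j$ be the Dirichlet eigenvalues. Choose $\lambda$ uniformly in $[K^2,K^2+D]$, where $D=K\sqrt{\log K}$. For a fixed table, let $\mathcal P_K(r)$ be the law of the unfolded point process $\{|\Omega|(\lambda_j-\lambda)/4\pi\}_j$. Let $\mathcal B(\rho)$ be the set of laws of superpositions of a Poisson process of intensity $\rho$ and an **independent** stationary point process $\Xi$ of intensity at most $1-\rho$. We metrize weak convergence by a bounded Lipschitz metric.

**Theorem 1.** *There is a measurable function $\rho>0$ on $\mathcal U$ with the following property. Let $r_0$ be smooth and $r=r_0+w$. Then, on the event $r\in\mathcal U$,*
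$$\operatorname{dist}\big(\mathcal P_K(r),\mathcal B(\rho(r))\big)\to0\quad\text{in probability as }K\to\infty .$$

The table does not depend on $K$ here. We shall deduce Theorem 1 from Theorem 2, which identifies the Poisson points as torus levels.

&nbsp;

We first fix a table of positive curvature and study deformations smaller than the wavelength. Put
$$H_0=-\nabla^2,\qquad\varepsilon=1/(K\log K),\qquad\Theta=\varepsilon K^2=K/\log K .$$
Fix a large $N$. Our estimates are uniform for $\|w\|_{C^N}\le2(\log K)^{1/4}$. The event $\|w\|_{C^N}>(\log K)^{1/4}$ has probability $o(1)$ and is discarded. Constants in $\lesssim$ never depend on $K$ or on the parameters $\delta,\delta',y,T$ introduced below.

Let $\mathbf n$ be the outer normal and $\mathbf e$ the radial unit vector. For a smooth $f(\phi)$ there is a holomorphic vector field $F$ on $\overline\Omega$ with $F\cdot\mathbf n=f\,\mathbf e\cdot\mathbf n$, depending linearly and continuously on $f$. Indeed, if $\Phi$ is the Riemann map of the disc onto $\Omega$, write $F\circ\Phi=z\Phi'F_1$. The boundary condition then prescribes $\operatorname{Re}F_1$ on the circle. Put $V_f=2\operatorname{Re}F'$.

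**Lemma 1.** *Within distance $O(D)$ of $K^2$, the eigenvalues of the table $r-\varepsilon w$ agree up to $o(1)$ with those of $H=H_0+\Theta V_w$ on $\Omega$.*

*Proof.* Take $f=w$. The conformal map $z\mapsto z-\varepsilon F(z)$ sends $\Omega$ to a table with polar function $r-\varepsilon w+O(\varepsilon^2\|w\|^2)$. It turns the eigenvalue problem into $H_0\psi=\lambda|1-\varepsilon F'|^2\psi$, and $|1-\varepsilon F'|^2=1-\varepsilon V_w+O(\varepsilon^2\|w\|^2)$. By min–max and domain monotonicity, the total error is $O(\varepsilon D\|w\|+\varepsilon^2K^2\|w\|^2)=o(1)$. ∎

Let $\nu$ be an invariant probability measure of the unit speed billiard flow, where gliding along the boundary is allowed. Put $m_\nu(f)=\int V_f\,d\nu$. Along a chord with direction $\mathbf u$, the derivative of $F\cdot\mathbf u$ is $\operatorname{Re}F'$. Hence $m_\nu(f)$ is the average, per unit time, of the sum over bounces of
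$$4f\,(\mathbf e\cdot\mathbf n)\sin\vartheta,\tag{3}$$
where $\vartheta$ is the angle with the boundary. For gliding motion it is the boundary average of $2f\,\mathbf e\cdot\mathbf n$ times the curvature. So $m_\nu$ is a positive measure on the circle. For the Liouville measure $\nu_L$ it has a bounded density.

We use two standard facts. In both, $C$ is a smooth function on $\overline\Omega$ plus a pseudodifferential operator of order zero supported in the interior, and $c$ is its symbol.

**(S)** Semiclassical measures of Dirichlet quasimodes with error $o(K)$ are invariant probability measures [14]. Consequently, suppose that $C=C^*$ and $\nu(c)\ge c_0$ for all invariant $\nu$. Then $\Pi C\Pi\ge(c_0-o(1))\Pi$ for every spectral projector $\Pi$ of $H_0$ on an interval of length $o(K)$ near $K^2$.

**(W)** Weyl's law and its microlocal version in the interior have remainder $O(K)$ [15]. Since $D\gg K$ and $\|H-H_0\|=o(K)$, every continuous $\chi(x)=O(x^{-2})$ satisfies
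$$\mathbb E_\lambda\operatorname{Tr}C\chi(H-\lambda)\to\frac{|\Omega|}{4\pi}\,\nu_L(c)\int\chi .$$

By a *KAM family* we mean a positive measure family of tori $\Lambda_\alpha$, indexed by
$$\mathcal D=\{\alpha\in[\alpha_1,\alpha_2]:\ |q\alpha-p|\ge\gamma q^{-2}\text{ for all integers }p\text{ and }q\geq1\}.$$
Each torus is swept out by a contractible invariant circle of a fixed iterate of the billiard map. On this circle the iterate is smoothly conjugate to the rotation by $\alpha$. The circles depend smoothly on $\alpha$ in the sense of Whitney, and their action has non-zero derivative in $\alpha$. We write $\nu_\alpha$ for the invariant measure on $\Lambda_\alpha$, and $m_\alpha=m_{\nu_\alpha}$.

The family is *exposed* if it has the following two properties.

**(E1)** There are uniformly bounded trigonometric polynomials $g_\alpha$ of bounded degree such that, for all invariant $\nu$,
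$$m_\nu(g_\alpha)-m_\alpha(g_\alpha)\ge\int\operatorname{dist}(\cdot,\Lambda_\alpha)^2\,d\nu .$$

**(E2)** Some trigonometric polynomial $g$ satisfies $|m_\alpha(g)-m_{\alpha'}(g)|\ge|\alpha-\alpha'|$.

Property (E1) says that one deformation pushes all other levels upwards relative to those of $\Lambda_\alpha$.

**Proposition.** *Let $r\in\mathcal U$, and let $I$ be the Birkhoff action around the two-bounce orbit. For small $u$, the circles with $u^2\le I\le u$ and Diophantine constant $\gamma=u^3$ form an exposed KAM family. They fill all but a fraction $O(u)$ of the disc $I\le u$. The smallness condition is locally uniform in $r$.*

*Proof.* Let $\mathcal R$ be the return map. In Birkhoff coordinates it is an integrable twist map up to $O(I^{n_0})$, where $n_0$ is large if $N_0$ is large. The KAM theorem [16,17,18] gives the family. It also shows that the circles, their conjugacies and their first $\alpha$-derivatives differ from the unperturbed ones by $O(u^{n_0-C})$ in any fixed $C^m$ norm. The excluded rotation numbers have measure $O(u^3)$. This gives the claim about the area.

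Let $\ell$ be the return time, and let $F_f$ be the sum of (3) over the two bounces. For measures supported near the orbit, $m_\nu(f)=\int F_f/\int\ell$, with integrals taken on the section.

Choose a trigonometric polynomial $g_1\ge0$ which vanishes only at the two bounce points, and exactly to second order there. Put $g_2=g_1^2$. By non-resonance, each of $\ell,F_{g_1},F_{g_2}$ is the sum of a polynomial in $I$, a coboundary $\varphi\circ\mathcal R-\varphi$, and $O(I^{n_0})$. The three polynomials are
$$G_0=c_0+O(I),\qquad G_1=c_1I+O(I^2),\qquad G_2=c_2I^2+O(I^3),$$
with all $c_i>0$. The derivative of $G_1/G_0$ is bounded below near $0$, so (E2) holds with a multiple of $g_1$.

For (E1), put $f=g_2-\beta g_1$ and $G=G_2-\beta G_1-mG_0$, with $\beta,m$ to be chosen. Let $I_\alpha$ be the action of the circle. Take symplectic coordinates $(\theta,t)$ in which the circle is $t=0$ and
$$\mathcal R(\theta,t)=(\theta+\alpha+O(t),\ t+O(t^2)).$$
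In these coordinates $F_f-m\ell$ equals $G(I_\alpha+t)$ plus a coboundary and a remainder $O(u^{n_0-C})$.

Now solve the cohomological equation of the rotation for the terms of order $t^0$ and $t^1$ of the remainder. Cut off the solutions at $|t|\sim u^2/4$. Up to another coboundary, the remainder near the circle becomes
$$s_0+s_1t+O(u^{n_0-C}t^2),$$
where $s_0,s_1=O(u^{n_0-C})$ are affine in $(\beta,m)$.

The equations $G(I_\alpha)+s_0=0$ and $G'(I_\alpha)+s_1=0$ form a linear system for $(\beta,m)$. Its determinant is close to $\pm c_0c_1$, and its solution is $O(u)$. Therefore $G''\ge c_2$ on a small disc $I\le I_0$ which does not depend on $u$.

For $|I-I_\alpha|\ge u^2/8$, the remainders are negligible compared with $(I-I_\alpha)^2$. Thus on the whole disc, $F_f-m\ell$ is cohomologous to a function that vanishes on the circle and dominates a multiple of the squared distance from it. In particular $m=m_\alpha(f)$. A multiple of $f$ therefore satisfies (E1) for measures supported inside a fixed invariant circle of this disc.

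The invariant measures that give no mass to the interior of that circle form a compact set. On this set $m_\nu(g_2)\ge c>0$, because $m_\nu(g_2)=0$ would force $\nu$ to live on the two-bounce orbit. Hence $m_\nu(f)-m\ge c-O(u)>0$ there. Every invariant measure is a convex combination of measures of these two kinds. ∎

In Theorem 1 we may take any measurable $\rho$ such that the table carries an exposed family of measure at least $\rho(r)$. The Proposition provides a positive choice.

&nbsp;

We now quantize a fixed exposed family, of Liouville measure $\rho$. Put
$$\mathfrak n(J)=\frac{|\Omega|}{4\pi}\,\nu_L\Big(\bigcup_{\alpha\in J}\Lambda_\alpha\Big),\qquad\varrho=\mathfrak n(\mathcal D)=\frac{\rho|\Omega|}{4\pi}.$$
Let $\mathbf I(\alpha)=(I_1,I_2)$ be the actions of $\Lambda_\alpha$. Let $\omega=(\alpha,1)/\ell(\alpha)$ be its frequency vector, where $\ell(\alpha)$ is the mean return time. Then $\omega\cdot\mathbf I=1$, $\omega\cdot d\mathbf I=0$ and $d\mathfrak n=\ell\,|dI_1|/8\pi^2$.

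The *labels* $n$ are the points $z_n$ of the Maslov-shifted lattice $2\pi\mathbb Z^2$ which lie within one cell diameter of the cone $\{k\mathbf I(\alpha):k>0,\ \alpha\in\mathcal D\}$. Let $\alpha_n$ index a nearest ray. Put $k_n=\omega(\alpha_n)\cdot z_n$ and $m_n=m_{\alpha_n}$. We only need labels with $k_n^2=K^2+O(D)$.

**Lemma 2.** *There are numbers $\mu_n^0=k_n^2+O(1)$ with the following property. For each real potential with $\|W\|_{C^{N-2}}=o(K)$ there are unit vectors $v_n(W)$ in the Dirichlet domain such that*
$$\|(H_0+W-\mu_n^0-\nu_{\alpha_n}(W))v_n(W)\|=o(1),\qquad\|v_n(W)-v_n(0)\|\lesssim\frac{1+\|W\|_{C^{N-2}}}{K}.$$
*They have semiclassical measure $\nu_{\alpha_n}$. Those whose $\alpha_n$ differ by a fixed amount are asymptotically orthogonal.*

*Proof.* For $W=0$ this is the usual construction [17,19], which we recall in order to follow $W$. Put $k=k_n$. Let $\mathcal K$ be Maslov's canonical operator on the pieces of $\Lambda_{\alpha_n}$ between reflections, and let $X$ generate the flow. Then
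$$(H_0+W-k^2)\mathcal Ka=\mathcal K(-2ikXa+Wa+\mathsf Da)+O((1+\|W\|)/k),$$
where $\mathsf D$ is a differential operator independent of $W$.

The defect $d=z_n-k\mathbf I(\alpha_n)$ is bounded, and $\omega\cdot d=0$. So, in angle variables, $a_0=e^{id\cdot\theta}$ satisfies $Xa_0=0$. It also has the monodromy that makes $\mathcal Ka_0$ single valued.

Take $a=e^{i\varphi}a_0+k^{-1}a_1$, where $2kX\varphi=\nu_{\alpha_n}(W)-W$ and $\varphi$ is continuous at reflections. On the section this is the cohomological equation of a Diophantine rotation. Hence $\varphi=O(\|W\|/k)$, with a loss of finitely many derivatives.

The next order is an equation of the same type for $a_1$, with jumps prescribed by the Dirichlet condition. Its solvability condition fixes the $O(1)$ term of the eigenvalue, and its data change by only $O(\|W\|/k)$ when $W$ is added. The remaining boundary value is $O(k^{-2})$. A boundary layer of width $1/k$ removes it at the cost of an error $O(k^{-1/2})$. The last two assertions follow by stationary phase. ∎

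The *regular levels* of the deformed table are thus $\mu_n=\mu_n^0+\Theta m_n(w)$. Put
$$x_n=\mu_n-\lambda,\qquad\eta=\sum_n\delta_{x_n},\qquad\xi=\sum_j\delta_{\lambda_j-\lambda},$$
where $\lambda_j$ are the eigenvalues of the table $r-\varepsilon w$.

**Theorem 2.** *Let a table of positive curvature carry an exposed KAM family. With probability tending to one, the points of $\eta$ in a bounded interval lie within $o(1)$ of distinct points of $\xi$. Moreover, for non-negative $a,b\in C_c^\infty(\mathbb R)$,*
$$\mathbb E_\lambda\Big[\Big(e^{-\eta(a)}-e^{-\varrho\int(1-e^{-a})}\Big)\,e^{-(\xi(b)-\eta(b))_+}\Big]\to0\tag{4}$$
*in probability with respect to $w$.*

In words, the regular levels are Poissonian and independent of the spectrum that remains when they are deleted. By Lemma 1 we may prove this for the eigenvalues of $H$. We begin with the first two moments of $\eta$.

**Lemma 3.** *Let $\chi\ge0$ be continuous with compact support in $\mathbb R\times\mathcal D$. Then*
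$$\mathbb E_\lambda\sum_n\chi(x_n,\alpha_n)\to\iint\chi\,dx\,d\mathfrak n,\tag{5}$$
*and, uniformly in $n$,*
$$\mathbb E_w\sum_{n'\ne n}\chi(\mu_{n'}-\mu_n,\alpha_{n'})\le\iint\chi\,dx\,d\mathfrak n+o(1).\tag{6}$$
*Both statements persist if the $\mu_n^0$ are changed by $O(1)$.*

*Proof.* The cells of the labels cover the cone and lie in a bounded neighbourhood of it. The window corresponds to a range of $k$ whose length tends to infinity, and $\mathcal D$ is closed. Comparing areas gives (5), because $\mu_n-\mu_n^0=o(D)$.

For (6), extend the density of $\mathfrak n$ continuously to a measure $\tilde{\mathfrak n}$ on an interval. Let $J$ be an interval of length $K^{-4/5}$ containing some $\alpha\in\mathcal D$. For $\alpha_n\in J$, Taylor's formula gives
$$k_n=\omega(\alpha)\cdot z_n+O(K^{-3/5}).\tag{7}$$
Confine $\mu_n^0$ to an interval of length $D'\le K$. The first lattice coordinate $n_1$ then takes $q\asymp K^{1/5}$ consecutive values. By (7), $\alpha n_1+n_2$ lies in a fixed interval of length $(1+o(1))\ell D'/4\pi K+O(K^{-3/5})$. The Erdős–Turán inequality bounds the discrepancy of $q$ consecutive multiples of $\alpha$ by $O(q^{-1/3})$. So the number of such labels is at most
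$$(1+o(1))\,(D'+CK^{14/15})\,\tilde{\mathfrak n}(J).\tag{8}$$

The difference $\mu_{n'}-\mu_n$ is Gaussian with standard deviation $\Theta s(\alpha_n,\alpha_{n'})$. The function $s$ is continuous, and $s\asymp|\alpha_n-\alpha_{n'}|$ by (E2). We distinguish three ranges of $d=|\alpha_n-\alpha_{n'}|$.

For $d\ge\delta$, divide $\mathcal D$ into short pieces, and the energy axis into intervals whose length is a small multiple of $\Theta$. Since $\Theta\gg K^{14/15}$, (8) bounds the sum of the Gaussian densities by an upper Riemann sum. This gives the right side of (6).

For a dyadic range of $d$ between $K^{-4/5}$ and $\delta$, use energy intervals of length $\Theta d$. The contribution is $O(d+K^{14/15}/\Theta)$. These ranges add up to $O(\delta)+o(1)$.

Finally, let $d\le K^{-4/5}$ and $|\mu_n^0-\mu_{n'}^0|\le K$. Then $|z_n-z_{n'}|\lesssim K^{1/5}$, so (7) and the Diophantine condition give $|\mu_n^0-\mu_{n'}^0|\gtrsim K^{3/5}$. The random part of the difference is only $O(K^{1/5}\|w\|)$, so these pairs contribute nothing. Let $\delta\to0$. ∎

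By (5) and (6), the labels with $x_n$ in a bounded interval have $\delta$-separated $\alpha_n$, except with probability $O(\delta)+o(1)$. Their quasimodes are then asymptotically orthonormal. This proves the first assertion of Theorem 2.

&nbsp;

We come to the conditional estimate. Choose $n$ uniformly among the labels with $\mu_n^0\in[K^2,K^2+D]$, independently of $w$. Write $\langle\,\cdot\,\rangle$ for the upper limit, as $K\to\infty$, of the expectation over $(n,w)$. Let $\delta$ be a small power of $2$, and put
$$\delta'=\delta^{24},\qquad A=2\delta'^{-2},\qquad T=\delta^{-56}.$$
We attach three operators to $n$.

The first is $V=V_{g_{\alpha_n}}-m_n(g_{\alpha_n})$, with $g_\alpha$ from (E1).

The second is the bump. Cover $\mathcal D$ by $O(1/\delta)$ intervals $J_j$ of length $\delta$. On a contractible circle the polar angle of the bounce point has a maximum, and this maximum is Lipschitz in $\alpha$. The derivative along the circle vanishes there, so a fraction $\gtrsim\delta^{1/2}$ of the bounces falls within $\delta$ of it. A suitably normalized Fejér kernel $f_j\ge0$ of degree $\asymp1/\delta$ therefore satisfies
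$$m_\alpha(f_j)\ge1\quad(\alpha\in J_j\cap\mathcal D),\qquad m_{\nu_L}(f_j)\lesssim\delta^{1/2},\qquad\|V_{f_j}\|_\infty\lesssim\delta^{-3}.\tag{9}$$
For $\alpha_n\in J_j$, put $B=V_{f_j}/m_n(f_j)$.

The third detects states close to the torus. Cover $\mathcal D$ by intervals $J_i'$ of length $\delta'$ with bounded overlap. Choose uniformly bounded interior symbols $p_i\ge0$, supported within $O(\delta')$ of the tori indexed by $J_i'$. Take them equal to a large constant where the orbits near these tori cross a fixed interior region. By invariance,
$$\nu(p_i)\ge2\nu\{\operatorname{dist}(\cdot,\Lambda_\alpha)\le\delta'\}\qquad(\alpha\in J_i'\cap\mathcal D).$$
For $\alpha_n\in J_i'$, let $P\ge0$ quantize $p_i$. By (E1), the symbol of $P+AV$ has mean at least $2$ for every invariant measure.

We next remove the level $n$ itself and make these operators exactly positive. Put $M=H-\mu_n$ and $v=v_n(\Theta V_w)$. Let $\Pi$ be the spectral projector of $H_0$ on $|H_0-\mu_n^0|\le K/\sqrt{\log K}$. Write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

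The operator $M$ differs from $H_0-\mu_n^0$ by $o(K/\sqrt{\log K})$. So, for bounded self-adjoint $C$ and fixed non-real $z$, the resolvent identity shows that $(1-\Pi)(M+C-z)^{-1}$ has norm $o(1)$. Its Hilbert–Schmidt norm is $o(1)(1+\|(M-i)^{-1}\|_2)$. Consequently only $\Pi C\Pi$ matters. A bounded change of $C$ which alters $\Pi C\Pi$ by $o(1)$ changes resolvents by $o(1)$ in norm. It changes the traces below by $o(1)(1+\|(M-i)^{-1}\|_2^2)$. We call such errors *negligible*.

By Lemma 2, $Mv=o(1)$ and $(1-\Pi)v=o(1)$. Comparing $W=V_f$ with $W=0$ in that lemma also gives $\Pi(V_f-m_n(f))v=o(1)$. So the line through $v$ splits off from $M$, $V$ and $B$, which act on it as $0$, $0$ and $1$.

By (S), $\Pi V\Pi$ and $\Pi B\Pi$ are $\ge-o(1)$, and $\Pi(P+AV)\Pi\ge\Pi$. Compress $V,B,P$ to the range of $\Pi$, add $o(1)$, and extend by the identity. Then compress these operators and $M$ to $v^\perp$. Up to negligible errors we obtain operators $M',V',B',P'$ on $v^\perp$ with
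$$V',B',P'\ge0,\qquad P'+AV'\ge1 .$$

**Lemma 4.** *For fixed $\tau\in\mathbb R$,*
$$\|(M'+\tau B'-i)^{-1}-(M'-i)^{-1}\|\to0$$
*in probability over $(n,w)$, when first $K\to\infty$ and then $\delta\to0$.*

*Proof.* For $C\in\{1,B',P'\}$ and $y\ge1$ put
$$X_C(t,y)=y\,\|C^{1/2}(M'+tV'-iy)^{-1}\|_2^2,\qquad N_C(y)=\langle X_C(0,y)^{1/4}\rangle .$$
We use fractional powers because the remaining spectrum might contain large clusters. Sums over $y$ run over powers of $2$.

*Step 1: direct estimates.* We claim that
$$N_1(y)\lesssim1,\qquad N_{B'}(y)\lesssim\delta^{1/8}\quad(y\ge1/\delta),\qquad N_{P'}(1)\lesssim\delta'^{1/12}.\tag{10}$$
For $Y_n(w)\ge0$ we have
$$\langle Y_n\rangle\lesssim\limsup\ \mathbb E\Big[y^{-1}\sum_{|x_n|\le y}Y_n\Big],$$
where $\lambda$ is taken uniform in the threefold enlarged window. If $|x_n|\le y$, recentring the resolvent from $\mu_n$ to $\lambda$ costs only a constant factor.

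By (W), $y\operatorname{Tr}|H-\lambda-iy|^{-2}$ has bounded mean. By Lemma 3, $\eta[-y,y]/y$ has bounded second moment. The Cauchy–Schwarz inequality gives $\langle X_1(0,y)^{1/2}\rangle\lesssim1$. This proves the first bound, and it shows that negligible errors can be dropped.

Let $\eta_j$ count the labels with $\alpha_n\in J_j$ and $|x_n|\le y$. For $y\ge1/\delta$, Lemma 3 gives $\mathbb E(\eta_j/y)^2\lesssim\delta^2$. By (S), (W) and (9), the mean modulus of $y\operatorname{Tr}V_{f_j}|H-\lambda-iy|^{-2}$ is $\lesssim\delta^{1/2}$. Apply Cauchy–Schwarz to each of the $O(1/\delta)$ intervals. The result is $N_{B'}(y)\lesssim\delta^{-1}\cdot\delta\cdot\delta^{1/8}$.

For the third bound, the spectrum beyond distance $L$ contributes at most a constant times $X_1(0,L)/L$. We may therefore replace the Lorentzian by a compactly supported $\chi\ge0$ with $\int\chi\lesssim1$. Put
$$\Gamma_i=\operatorname{Tr}\operatorname{Op}(p_i)\chi(H-\lambda)-\sum_{n'}\chi(x_{n'})\,\nu_{\alpha_{n'}}(p_i).$$
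Bessel's inequality for the quasimodes gives $\Gamma_i\ge-o(1)$ in probability. The negative part is bounded in $L^2$ by Lemma 3, so its mean tends to zero. By (W) and (5), $\limsup\mathbb E\sum_i(\Gamma_i)_+$ is then bounded by a constant times the measure of the points that lie within $O(\delta')$ of the family but not on it. This measure is
$$\lesssim\delta'+\sum_qq\min(q^{-3},\delta')\lesssim\delta'^{1/3}.$$
The trace on $v^\perp$ is $\Gamma_i$ plus the terms with $n'\ne n$, and these terms have mean $O(\delta')$ by (6). Cauchy–Schwarz completes the proof of (10).

*Step 2: spectral averaging.* The shift $w\mapsto w+tg_{\alpha_n}/\Theta$ leaves the label fixed and replaces $M$ by $M+tV$. Since $\Theta\to\infty$, its Cameron–Martin density tends to $1$ in $L^2$. Step 1 bounds $X_C^{1/4}$ in $L^2$. So for fixed $t$, the means of $X_C(t,y)^{1/4}$ and $X_C(0,y)^{1/4}$ differ by $o(1)$.

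The resolvent identity gives $X_C(t,y)\le C_\delta(1+|t|)^2X_1(0,y)$. By dominated convergence we may integrate the previous statement against the Cauchy measure
$$c_T(dt)=\frac{T\,dt}{\pi(t^2+T^2)}.$$

Since $V'\ge0$, the resolvent $(M'+tV'-iy)^{-1}$ is bounded and holomorphic for $\operatorname{Im}t<0$. Put
$$R(y)=(M'-iTV'-iy)^{-1},\qquad\Psi_C(y)=\operatorname{Tr}C\operatorname{Im}R(y).$$
Poisson's formula gives $\Psi_C(y)=\int X_C(t,y)\,c_T(dt)$. Jensen's inequality then yields
$$N_C(y)\le\langle\Psi_C(y)^{1/4}\rangle .\tag{11}$$
Positive powers of the Hilbert–Schmidt norm of a holomorphic operator function are subharmonic. Applying this to finite rank truncations and passing to the limit, we get
$$\big\langle(y\|C^{1/2}R(y)\|_2^2)^{1/4}\big\rangle\le N_C(y),\qquad\big\langle(y\|R(y)C^{1/2}\|_2^2)^{1/4}\big\rangle\le N_C(y).\tag{12}$$

Next, $\partial_yR=iR^2$ and $\operatorname{Im}R=R(y+TV')R^*=R^*(y+TV')R$. Therefore
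$$|\Psi_C'(y)|\le\|C^{1/2}R(y)\|_2\,\|R(y)C^{1/2}\|_2,\qquad\Psi_C(T)\lesssim T\|C^{1/2}R(T)\|_2^2 .$$
Increasing $y$ raises each of these norms by at most a factor $2$, by the resolvent identity. Integrate over dyadic intervals and use (12). This gives
$$\langle\Psi_C(y_1)^{1/4}\rangle\lesssim\sum_{y_1\le y\le T}N_C(y).\tag{13}$$

*Step 3: from long to short energy scales.* By (10) and (13), $\langle\Psi_1(1)^{1/4}\rangle\lesssim\log T$. From $P'+AV'\ge1$ and $T\|V'^{1/2}R(1)\|_2^2\le\Psi_1(1)$ we obtain
$$\|R(1)\|_2^2\le\|P'^{1/2}R(1)\|_2^2+(A/T)\Psi_1(1).$$
Hence, by (10) and (12),
$$\langle\|R(1)\|_2^{1/2}\rangle\lesssim\delta'^{1/12}+(A/T)^{1/4}\log T\lesssim\delta^2\log(1/\delta).$$
For $1\le y\le1/\delta$, the bound on $\Psi'$ gives
$$\Psi_{B'}(y)\le\Psi_{B'}(1/\delta)+4\delta^{-1}\|B'\|\,\|R(1)\|_2^2 .$$
Combine this with $\|B'\|\lesssim\delta^{-3}$, (10), (11) and (13). We find the conditional Weyl law
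$$N_{B'}(y)\lesssim\delta^{1/8}\log(1/\delta)\qquad(1\le y\le T).\tag{14}$$

*Step 4: conclusion.* Put $G=(M'-i)^{-1}$ and $Z=B'^{1/2}GB'^{1/2}$. For real $x$,
$$|x-i|^{-1}\lesssim T^{-1}+\sum_{1\le y\le T}\frac{y}{x^2+y^2}.$$
It follows that $\|Z\|\lesssim\|B'\|/T+\sum_{y\le T}X_{B'}(0,y)$, which tends to zero in probability by (14). The difference of resolvents in the lemma equals
$$-\tau\,GB'^{1/2}(1+\tau Z)^{-1}B'^{1/2}G .$$
When $\|\tau Z\|\le1/2$, its norm is at most $2|\tau|X_{B'}(0,1)$. This also tends to zero by (14). ∎

&nbsp;

*Proof of Theorem 2.* Let $U(\lambda)$ be the expression in square brackets in (4), and let $\lambda'$ be an independent copy of $\lambda$. It suffices to show that $\mathbb E[U(\lambda)U(\lambda')]\to0$, because this is the mean square of (4). For $0\le s\le1$ put
$$Y=e^{-s\eta(a)}\,e^{-(\xi(b)-\eta(b))_+}\,U(\lambda'),\qquad\mathcal F(s)=\mathbb EY .$$
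Let $Y_n=e^{sa(x_n)}Y$, so that the point $x_n$ is omitted from the first factor. With $\psi=ae^{-sa}$ we have
$$-\mathcal F'(s)=\mathbb E\sum_n\psi(x_n)Y_n .\tag{15}$$

Integrating over $\lambda$ turns this sum into an average over $(n,w)$ and a bounded variable $x_n$. In the $n$-th term make the shift
$$w\mapsto w+\frac{\tau f_j}{\Theta\,m_n(f_j)},\qquad\alpha_n\in J_j .$$
It changes the Gaussian measure by $o(1)$ in total variation, and it moves $x_n$ by exactly $\tau$. We check that it hardly changes $Y_n$.

* The statistic $\xi(b)-b(x_n)$ changes from $\operatorname{Tr}b(M'+x_n)$ to $\operatorname{Tr}b(M'+\tau B'+x_n)$, up to $o(1)$. The number of eigenvalues in a bounded interval is tight by (10). So this change is small in probability by Lemma 4.
* Any other regular level moves with speed at most $m_{n'}(f_j)$. By (6) and (9), the mean change in the statistics of these levels is $O(|\tau|\delta^{1/2})+o(1)$.
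* The energy $\lambda'$ is independent of $(n,w)$. First order perturbation theory, together with (S), (W), (5) and (9), bounds the mean change of $U(\lambda')$ by $O(|\tau|\delta^{1/2})+o(1)$.

Let $K\to\infty$ and then $\delta\to0$. We conclude that $\psi(x_n)$ in (15) can be replaced by $\psi(x_n+\tau)$ with an error $o(1)$. It can therefore be replaced by
$$\psi_L(x_n)=\frac1L\int_0^L\psi(x_n+\tau)\,d\tau .$$
Since $\psi_L=O(1/L)$, and $Y_n=Y$ unless $x_n\in\operatorname{supp}a$, replacing $Y_n$ by $Y$ now costs $O(1/L)$. By Lemma 3, $\sum_n\psi_L(x_n)$ has limiting mean $\varrho\int\psi$ and variance at most $O(1/L)+o(1)$. Letting $L\to\infty$ gives
$$\mathcal F'(s)+\varrho\Big(\int ae^{-sa}\Big)\mathcal F(s)\to0,$$
boundedly in $s$. Integration yields
$$\mathcal F(1)-e^{-\varrho\int(1-e^{-a})}\mathcal F(0)\to0 .$$
The left side is $\mathbb E[U(\lambda)U(\lambda')]$. ∎

*Proof of Theorem 1.* First keep the base table fixed. Every sequence of $K$ has a subsequence along which, for almost every $w$, Theorem 2 holds for a countable dense set of test functions. The laws of $(\eta,\xi)$ with respect to $\lambda$ are tight by Weyl's law, and their limits are stationary. In each limit $\xi-\eta$ is a point process. By (4), $\eta$ is Poisson and independent of it. The unfolded intensity of $\xi$ is at most $1$ by Fatou's lemma. Since $\mathcal B(\rho)$ decreases as $\rho$ increases, every $r'\in\mathcal U$ satisfies
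$$\operatorname{dist}\big(\mathcal P_K(r'-\varepsilon w),\mathcal B(\rho(r'))\big)\to0\quad\text{in probability}.\tag{16}$$

Now let $w',w$ be independent copies of the Gaussian function, and put
$$r'=r_0+w',\qquad r=r_0+\sqrt{1-\varepsilon^2}\,w'-\varepsilon w .$$
For every $K$, the table $r$ has exactly the law in Theorem 1. It differs from $r'-\varepsilon w$ by $O(\varepsilon^2\|w'\|)$. By domain monotonicity, this changes the relevant eigenvalues by $O(\varepsilon^2K^2\|w'\|)=o(1)$.

Apply (16) conditionally on $w'$ and use dominated convergence. Finally, $r$ and $r'$ have the same law, and $r-r'\to0$ in probability. Extend $\rho$ by zero outside $\mathcal U$. Lusin's theorem gives $\rho(r)-\rho(r')\to0$ in probability. Since $\mathcal B(\rho)$ depends continuously on $\rho$, this completes the proof. ∎

The set $\mathcal B(\rho)$ is convex. Averaging over windows shows that Theorem 1 also holds when $\lambda$ is uniform in $[0,K^2]$.

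Finally we return to the two statistics considered in [3]. Every sequence of $K$ has a subsequence along which the following holds for almost every table in $\mathcal U$. Each limit of the unfolded spectrum has gap probability and number variance
$$E(S)=e^{-\rho S}E_\Xi(S),\qquad\Sigma^2(L)=\rho L+\Sigma_\Xi^2(L),$$
where $\Sigma^2_\Xi$ may be infinite. These are the Berry–Robnik product formula and the corresponding addition formula, with the true statistics of the remaining levels in place of the GOE.

In this letter we have proved assumptions (i) and (ii) for the core of a stable island in generic smooth plane billiards, without any hypothesis on the surrounding dynamics. Theorem 2 applies in particular to sub-wavelength deformations of Prosen's table (2).

We have not proved (1) in full. The constant $\rho$ counts only an exposed family, so it is in general smaller than the regular fraction $\rho_1$. The process $\Xi$ contains the other regular levels as well as the chaotic ones. It includes Shnirelman's time-reversal doublets [20], since our random tables have no symmetry to factor out. Identifying the chaotic part as GOE is a form of the Bohigas–Giannoni–Schmit conjecture and is not addressed here. The convergence is in probability and comes without a rate, so it does not locate the crossover from the Brody regime seen in [3].
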